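\documentclass[reqno, 12pt]{amsart}
\usepackage{a4wide, amsfonts, amssymb, amsmath, amsthm, enumitem}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sP}{\mathcal{P}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}
\title[Families of homogeneous spaces]{Rational curves on families of homogeneous spaces over finite fields}
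\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 {\em Mathematics Subject Classification} 14M20 (primary), 14G15, 14M17, 12G10, 11T06 (secondary).}

\begin{abstract}
We show that a variety fibred over the projective line in almost homogeneous spaces of connected linear groups is unirational over every finite field. On a smooth projective model of a tower of homogeneous spaces with connected stabilisers we join any two rational points by a rational curve. Both results come from a field of dimension one which is a union of rational function fields over the given finite field.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
An integral variety $X$ over a field $k$ is \emph{unirational} if it is dominated over $k$ by a projective space. A standard way to prove this is to fibre $X$ over $\PP^1$ in varieties which are unirational as soon as they have a sufficiently general point, and then to find a rational curve which is not contained in a fibre. A large supply of such fibres comes from linear algebraic groups. We say that a variety $V$ over a perfect field $L$ is \emph{almost homogeneous} if a connected linear group over $L$ acts on $V$ with a geometrically dense orbit. Smooth conics and quadrics, Severi--Brauer varieties, torsors under tori and spherical varieties are all of this kind. The difficulty lies in finding the rational curve over $k$ itself. This paper deals with the case of a finite field $k$.

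The problem goes back to Iskovskikh \cite{Isk67}, who asked whether a conic bundle over $\PP^1$ with a rational point is unirational. Over local fields of characteristic zero Koll\'ar \cite[Cor.~1.8]{Kol99} proved this for all smooth proper varieties fibred over $\PP^1$ in almost homogeneous spaces. He deduced the same for the reductions of such a variety over a number field, with a rational point, at all but finitely many primes \cite[Cor.~1.9]{Kol99}. His curves come from points on an auxiliary variety. Over a finite field these are supplied by the Weil bounds, so the field has to be large in terms of $X$.

Over a fixed finite field $\FF_q$ the question was raised for conic bundles by Yanchevski\u{\i}, see \cite[Question~1.3]{Bou24}. Let $q$ be odd and let $\delta$ be the degree of the locus of non-split fibres. Unirationality was obtained by Mestre \cite{Mes96} when $q \ge \delta^2 2^{\delta - 3}$ and by Koll\'ar and Mella \cite{KM17} when $\delta \le 7$. Boughattas \cite[Thm.~1.5]{Bou24} treated the case where this locus consists of rational points, one point of degree at most two and one point of odd degree. Our first result covers all almost homogeneous fibres. It puts no condition on the field, the group, the stabiliser or the degenerate fibres.

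\begin{theorem}
\label{thm:unirational}
Let $X$ be an integral variety over a finite field $k$ and let $X \to \PP^1_k$ be a dominant morphism. Assume that over the perfect closure of $k(t)$ the generic fibre, with its reduced structure, is almost homogeneous. Then $X$ is unirational over $k$.
\end{theorem}

For a projective generic fibre it is enough to have the group action over the algebraic closure of $k(t)$, as in \cite{Kol99}. This is explained in Remark~\ref{rem:geometric}. Theorem~\ref{thm:unirational} applies for instance to every norm equation
\[
N_{L/k(t)}(z) = P(t),
\]
where $L/k(t)$ is a finite separable extension and $P \in k(t)^*$. It also gives the following descent statement for varieties with a large group of automorphisms.

\begin{theorem}
\label{thm:complexity}
Let $X$ be a geometrically integral variety over a finite field $k$ on which a connected linear group acts with a geometric orbit of codimension at most one. If $X$ is unirational over $\bar{k}$, then it is unirational over $k$.
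\end{theorem}

We turn to curves through prescribed points. Two rational points on a projective variety are \emph{$R$-equivalent} if they are linked by a chain of rational curves defined over the ground field. Koll\'ar and Szab\'o \cite[Thm.~7]{KS03} showed that $R$-equivalence is trivial on a smooth projective separably rationally connected variety over $\FF_q$ when $q$ is large in terms of its degree and dimension. They asked whether the condition on $q$ can be removed \cite[Question~11]{KS03}. A class of conic bundles for which it can is given in \cite[Thm.~1.8]{Bou24}.

We call $X$ a \emph{tower of homogeneous spaces} if there are dominant rational maps
\[
X = X_m \dashrightarrow X_{m - 1} \dashrightarrow \dots \dashrightarrow X_0 = \Spec k
\]
of geometrically integral varieties such that each generic fibre is birational to a homogeneous space, with connected geometric stabilisers, of a connected linear group over the function field of the base. A family of torsors under tori over a rational variety of any dimension is an example. Our next result answers the question of Koll\'ar and Szab\'o over finite fields for this class, and it does so with a single curve.

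\begin{theorem}
\label{thm:two points}
Let $X$ be a smooth projective tower of homogeneous spaces over a finite field $k$. Then for any $x_0, x_\infty \in X(k)$ there is a $k$-morphism $\PP^1_k \to X$ which sends $0$ to $x_0$ and $\infty$ to $x_\infty$.
\end{theorem}

All three theorems are consequences of one statement about fields. Recall that a field has \emph{dimension at most one} if each of its finite extensions has trivial Brauer group. The usual way to reach such a field from $k(t)$ is to extend the constants. We show that one can get there without changing either the constants or the genus.

\begin{theorem}
\label{thm:tower}
Let $k$ be a finite field of characteristic $p$. There is a chain of finite separable extensions
\[
k(t) = k(u_0) \subset k(u_1) \subset k(u_2) \subset \cdots
\]
whose union has dimension at most one. Moreover, each $u_{i - 1}$ is a polynomial in $u_i$ over $\Fp$ without constant term.
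\end{theorem}

By class field theory this is a matter of making local degrees divisible by a given integer. The Riemann--Hurwitz formula leaves little room for doing so by tame ramification, so we have to enlarge the residue fields. This is the content of our last theorem, whose proof takes up most of the paper.

\begin{theorem}
\label{thm:polynomial}
Let $S \subset \Fpbar^*$ be a finite set and let $n \ge 1$. Then there is $f \in \Fp[u]$ with $f' \neq 0$ and $f(0) = 0$ such that
\[
n \mid [\Fp(x) : \Fp(f(x))] \quad \text{for every } x \in \Fpbar \text{ with } f(x) \in S.
\]
\end{theorem}

The role of such covers for $n = 2$ is clear from \cite{Mes96} and \cite{Bou24}, where they are built from quadratic maps. Our construction for a prime $n = \ell \neq p$ runs as follows. A point of $S$ has on average one rational preimage under an $\ell$-th power map, and its other preimages have relative degree $\ell$ and can be forgotten. To do better than the average we move $S$ by additive polynomials and power maps, chosen so that they permute a large finite field and so that all their other preimages can be forgotten too. These permutations generate a group with an orbit which contains almost the whole field. Averaging over this group allows us to reduce the number of points which remain, until none is left. We do not obtain a useful bound for the degree of $f$. Nor do we settle the stronger question \cite[Question~12]{KS03} on extending morphisms from arbitrary finite subschemes of a curve.

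The paper has the following structure. In Section~\ref{sec:neutral} we construct the group of permutations and in Section~\ref{sec:orbit} we find its large orbit. Section~\ref{sec:iterates} concerns the fibres of the iterates of $1 - u^\ell$. Theorems~\ref{thm:polynomial} and \ref{thm:tower} are proved in Sections~\ref{sec:polynomial} and \ref{sec:tower}. The geometric results are deduced in Sections~\ref{sec:unirational} and \ref{sec:two points}.

\subsection*{Notation}
Linear groups and homogeneous spaces are assumed to be smooth, and homogeneous spaces are non-empty. For $x \in \Fpbar$ we put $\deg x = [\Fp(x) : \Fp]$. We let $\sP$ be the set of $f \in \Fp[u]$ with $f' \neq 0$, which is closed under composition. We write $\sigma$ for the map $x \mapsto x^p$. Thus $L = \sum c_i T^i \in \Fp[T]$ gives rise to the additive polynomial $L(\sigma) = \sum c_i u^{p^i}$. The divisor function is denoted by $\tau$ and the number of distinct monic irreducible factors of $T^d - 1$ over $\Fp$ by $\omega_d$. For every $\varepsilon > 0$ we have the standard bounds
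\begin{equation}
\label{eq:divisor}
\tau(Q - 1) \ll_\varepsilon Q^\varepsilon, \qquad 2^{\omega_d} \ll_{p, \varepsilon} Q^\varepsilon, \qquad \text{where } Q = p^d.
\end{equation}
In Sections~\ref{sec:neutral}--\ref{sec:iterates} we fix a prime $\ell \neq p$.

\section{Neutral polynomials}
\label{sec:neutral}
In this section we produce polynomials which permute a given finite field and create no new points that need attention.

\subsection{Surviving points}
For $f \in \sP$ and $S \subset \Fpbar$ let
\[
f^*S = \left\{x \in \Fpbar \ : \ f(x) \in S \text{ and } \ell \nmid \frac{\deg x}{\deg f(x)}\right\}.
\]
Our aim is to make this set empty. Since degrees multiply in towers, we have
\begin{equation}
\label{eq:composition}
(f \circ g)^*S = g^*(f^*S).
\end{equation}

Fix a finite field $E = \FF_{p^D}$. We call $g \in \sP$ \emph{neutral} if it permutes $E$ and if $\ell \mid [E(x) : E]$ for every $x \notin E$ with $g(x) \in E$. A composite of neutral polynomials is neutral. Hence the permutations of $E$ which they induce form a submonoid of a finite group, and so a group. We denote it by $\Gamma$. Its elements commute with $\sigma$ and therefore preserve degrees. If $g(x) \in E$, then $[E(x) : E]$ divides $\deg x / \deg g(x)$. It follows that
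\begin{equation}
\label{eq:neutral}
g^*S = \{x \in E \ : \ g(x) \in S\} \quad \text{for $g$ neutral and } S \subset E.
\end{equation}

\subsection{Elements of the group}
The next lemma gives all the elements of $\Gamma$ that we shall use.

\begin{lemma}
\label{lem:elements}
The group $\Gamma$ contains the following permutations of $E$.
\begin{enumerate}[label=\emph{(\roman*)}]
\item The translation $x \mapsto x + 1$.
\item The map $L(\sigma)$ for every $L \in \Fp[T]$ coprime to $T^D - 1$.
\item The map $x \mapsto x^m$ for every $m \ge 1$ which is coprime to $p^D - 1$ and congruent to $1$ modulo the $\ell$-part of $p^D - 1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is clear. For the rest fix $e \ge 2$ with $\ell^e \nmid D$.

To prove (ii) take a finite field $k'$ of characteristic $p$ with $\ell^e \mid \#k'^*$ and a generator $\gamma$ of $k'^*$. Put $R = \Fp[T]/(T^D - 1)$. The norm $(R \otimes k')^* \to R^*$ is surjective. Indeed, filtering by the powers of the radical of $R$ reduces this to the surjectivity of the norm and the trace for finite fields. Let $L_1$ be a unit whose norm is the class of $L$. By Dirichlet's theorem for $k'[T]$ \cite[Ch.~4]{Ros02} there is a monic irreducible $L_2 \in k'[T]$ with
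\[
L_2 \equiv L_1 \bmod (T^D - 1), \qquad L_2(0) = \gamma.
\]
Let $L_3 \in \Fp[T]$ be the norm of $L_2$. Then $L_3 \equiv L \bmod (T^D - 1)$ and $L_3(0) \neq 0$. Thus $L_3(\sigma)$ lies in $\sP$ and induces the permutation $L(\sigma)$ of $E$.

If $z$ is a root of $L_2$, then $N_{k'(z)/k'}(z) = \pm\gamma$ is a power of $z$. Since $e \ge 2$, the order of $\pm \gamma$ is divisible by $\ell^e$. The same therefore holds for the order of every root of $L_3$. Assume now that $x \notin E$ and $L_3(\sigma)x \in E$, and put $j = [E(x) : E]$. We can write $x = x_0 + \kappa$ with $x_0 \in E$, where $\kappa \neq 0$ is killed by both $L_3(\sigma)$ and $\sigma^{Dj} - 1$. So $L_3$ and $T^{Dj} - 1$ have a common root. This gives $\ell^e \mid Dj$ and hence $\ell \mid j$. Thus $L_3(\sigma)$ is neutral.

To prove (iii) put $N = \ell^e(p^D - 1)$. Let $m'$ be congruent to $1$ modulo the $\ell$-part of $N$ and to $m$ modulo its prime-to-$\ell$ part. As $p$ is unramified in $\QQ(\mu_N)$, it is not an $\ell$-th power there. The automorphism $\zeta \mapsto \zeta^{m'}$ of $\QQ(\mu_N)$ fixes $\mu_\ell$. It thus extends to an automorphism of $\QQ(\mu_N, p^{1/\ell})$ which fixes no $\ell$-th root of $p$. Chebotarev's theorem gives a prime $m_1 \nmid pN$ with $m_1 \equiv m' \bmod N$ such that $p$ is not an $\ell$-th power modulo $m_1$. Since $\ell^e \mid m_1 - 1$, the order of $p$ modulo $m_1$ is divisible by $\ell^e$.

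The polynomial $u^{m_1} \in \sP$ induces $x \mapsto x^m$ on $E$. If $x \notin E$ and $x^{m_1} \in E$, then $x$ is the product of an element of $E^*$ and a primitive $m_1$-th root of unity. With $j = [E(x) : E]$ we get $p^{Dj} \equiv 1 \bmod m_1$. Once more $\ell^e \mid Dj$, and so $u^{m_1}$ is neutral.
\end{proof}

\section{The large orbit}
\label{sec:orbit}
Let $F \subset E$ be a subfield with $Q = p^d$ elements. We regard it as an $\Fp[T]$-module on which $T$ acts as $\sigma$. By the normal basis theorem it is isomorphic to $\Fp[T]/(T^d - 1)$, and its generators are called \emph{normal}. A unit of any quotient of $\Fp[T]/(T^D - 1)$ lifts to a unit. Hence Lemma~\ref{lem:elements}(ii) shows that the generators of any given cyclic submodule of $F$ lie in one $\Gamma$-orbit. We write $\sO_F$ for the orbit which contains the normal elements. All of its elements have degree $d$. It is important that the lower bounds on $Q$ in this section do not depend on $E$.

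\subsection{Elements of large order}
We first show that $\sO_F$ is almost all of $F$. The character sum argument is the one used by Carlitz \cite{Car52} and Davenport \cite{Dav68} for primitive normal bases.

\begin{proposition}
\label{prop:orbit}
Assume that $Q$ is sufficiently large in terms of $p$ and $\ell$. Then $\sO_F$ contains every element of $F^*$ of order at least $Q^{3/4}$, and
\[
\#(F \setminus \sO_F) \le Q^{4/5}.
\]
\end{proposition}

\begin{proof}
Let $z$ have order at least $Q^{3/4}$. Write $z = z_0z_1$, where the order of $z_0$ is a power of $\ell$ and the order $h$ of $z_1$ is prime to $\ell$. The $\ell$-part of $p^d - 1$ is $O_{p, \ell}(d)$, so we may assume that $h \ge Q^{2/3}$. By Lemma~\ref{lem:elements}(iii) the orbit of $z$ contains $z_0y$ for every generator $y$ of $\langle z_1 \rangle$. We shall show that one of these elements is normal.

The indicator function of the normal elements is $\sum_L \mu(L) \mathbf{1}_{L(\sigma)F}$, where $L$ runs over the monic square-free divisors of $T^d - 1$. The indicator function of an additive subgroup is an average of additive characters. Our function can thus be written as
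\[
\rho + \sum_{\psi \neq 1} c_\psi \psi, \qquad \rho = \prod_{P \mid T^d - 1}\left(1 - p^{-\deg P}\right) \ge 2^{-\omega_d}, \qquad \sum_{\psi \neq 1} |c_\psi| \le 2^{\omega_d},
\]
with $P$ running over monic irreducible polynomials. By the evaluation of the modulus of Gauss sums, the sum of a non-trivial $\psi$ over a coset of any subgroup of $F^*$ has modulus at most $Q^{1/2}$. M\"obius inversion bounds the sum of $\psi(z_0y)$ over the generators $y$ by $\tau(h)Q^{1/2}$. There are at least $h/\tau(h)$ generators. So the number of those for which $z_0y$ is normal is at least
\[
2^{-\omega_d}\frac{h}{\tau(h)} - 2^{\omega_d}\tau(h)Q^{1/2}.
\]
This is positive for large $Q$ by \eqref{eq:divisor}. It follows that $F \setminus \sO_F$ has at most $1 + \tau(Q - 1)Q^{3/4}$ elements, and \eqref{eq:divisor} gives the second assertion.
\end{proof}

\subsection{Roots of unity}
The points with which we shall start have very small order. We show next that they belong to the large orbit nevertheless. The lower bound for the order of a subgroup by counting products of linear factors is familiar from \cite{AKS04}.

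\begin{proposition}
\label{prop:roots}
Let $Q_0$ be an even power of $p$ and put $M = Q_0 - 1$. Let $x \in E^*$ have order $N$, where every prime factor of $N$ divides $M$. Then the following holds.
\begin{enumerate}[label=\emph{(\roman*)}]
\item We have $\deg x \ge N/M$.
\item If $N$ is sufficiently large in terms of $M$ and $\ell$, then $x \in \sO_{\Fp(x)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Note that $4 \mid M$ if $M$ is even. For each prime $m \mid M$ the $m$-adic valuation of $Q_0^i - 1$ is therefore equal to that of $Mi$. Thus $Q_0$ has order $N/c$ modulo $N$, where $c = \gcd(N, M)$. Its powers then run over all residues modulo $N$ which are $1$ modulo $c$. In other words, the conjugates of $x$ over $\FF_{Q_0}$ are the $N/c$ elements $x^{1 + ci}$. This proves (i).

Put $F = \Fp(x)$ and $F' = \Fp(x^c)$. Let $Q = p^d > N$ and $Q'$ be their cardinalities and let $n = [F : F']$, so that $n \le M$ and $Q' = Q^{1/n}$. Let $V \subset F$ be the submodule generated by $x$. By the above it contains $xF'$. Hence $V = \sum_i \sigma^i(xF')$ is a vector space over $F'$. The generators of the module $V$ lie in the orbit of $x$, and their proportion in $V$ is at least $2^{-\omega_d}$.

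Call $v \in V$ \emph{exceptional} if $1 + v$ is zero or has order less than $Q^{3/4}$. We claim that the proportion of exceptional elements in $V$ is
\begin{equation}
\label{eq:exceptional}
\ll_M \tau(Q - 1) Q^{-1/(4M)}.
\end{equation}
Granting this, \eqref{eq:divisor} shows that some generator $v$ is not exceptional. Then $1 + v \in \sO_F$ by Proposition~\ref{prop:orbit}, and (ii) follows from Lemma~\ref{lem:elements}(i).

To prove the claim we divide $V$ into the lines $v + xF'$. Adding $1$ turns such a line into $x(\alpha + F')$ with $\alpha = (1 + v)/x$. Let $F' \subset F'' \subsetneq F$ be an intermediate field. The set of $v \in V$ with $\alpha \in F''$ is either empty or an affine $F'$-subspace. It does not contain $0$, because $x \notin F''$. So the lines with $F'(\alpha) \neq F$ make up a proportion at most $n/Q'$ of $V$.

Consider a line with $F'(\alpha) = F$ and a subgroup $H \subset F^*$ of order less than $Q^{3/4}$. Let $s$ be the number of $\lambda \in F'$ with $x(\alpha + \lambda) \in H$. Distinct monic polynomials of degree $n$ over $F'$ take distinct values at $\alpha$. Hence the products $x^n(\alpha + \lambda_1) \cdots (\alpha + \lambda_n)$, formed from the $n$-element subsets of these $\lambda$, are distinct elements of $H$. If $s \ge n$, then
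\[
\left(\frac{s}{n}\right)^n \le \binom{s}{n} \le Q^{3/4}.
\]
In all cases $s \le nQ'^{3/4}$. As $F^*$ has $\tau(Q - 1)$ subgroups, at most $1 + n\tau(Q - 1)Q'^{3/4}$ of the $Q'$ points of the line are exceptional. This gives \eqref{eq:exceptional} and finishes the proof.
\end{proof}

\section{Fibres of an iterated polynomial}
\label{sec:iterates}
Let $\phi = 1 - u^\ell \in \sP$ and let $\phi_i$ be its $i$-th iterate, with $\phi_0 = u$. The purpose of this section is to show that $\phi_r$ has many fibres with more than $r$ rational points. Fix a primitive $\ell$-th root of unity $\zeta \in \Fpbar$.

\begin{lemma}
\label{lem:irreducible}
For every $i \ge 0$ the polynomial $\phi_i(x) - \zeta\phi_i(y)$ is irreducible over $\Fpbar$.
\end{lemma}

\begin{proof}
We may assume that $i \ge 1$. Put $K = \Fpbar(y)$ and $c = \zeta\phi_i(y)$. The only zero of $\phi'$ is $0$, and $\phi$ interchanges $0$ and $1$. Thus the finite critical values of all iterates lie in $\{0, 1\}$. It follows that the roots of $1 - c$ are simple. It also follows that the solutions of $\phi_{i - 1}(y) = \zeta$ are simple roots of $c$. So neither $c$ nor $1 - c$ is an $\ell$-th power in $K$.

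Let $x_0 = c$ and choose $x_{j + 1}$ in an algebraic closure of $K$ with $x_{j + 1}^\ell = 1 - x_j$, so that $\phi_j(x_j) = c$. We show by induction that $[K(x_j) : K] = \ell^j$. If this holds for $j$, then the norm of $1 - x_j$ to $K$ is $\pm(\phi_j(1) - c)$. This is $\pm c$ or $\pm(1 - c)$. Hence $1 - x_j$ is not an $\ell$-th power in $K(x_j)$, which gives the assertion for $j + 1$. Thus $\phi_i(x) - c$ is irreducible in $K[x]$. Its leading coefficient is $\pm 1$, and Gauss's lemma completes the proof.
\end{proof}

For a finite field $F$ of characteristic $p$ and $\theta \in F$ let
\[
\nu_{F, r}(\theta) = \#\{x \in F \ : \ \phi_r(x) = \theta\}.
\]

\begin{proposition}
\label{prop:fibres}
Let $r \ge 1$ and $\Delta = \ell^r$. Assume that $F$ contains $\zeta$ and has $Q \ge 16\Delta^6$ elements. Then
\[
\#\{\theta \in F \ : \ \nu_{F, r}(\theta) > r\} \ge \frac{Q}{2\Delta^2}.
\]
Moreover, if $\Fp(\theta) = F$, then $\phi_r^*\{\theta\} = \{x \in F : \phi_r(x) = \theta\}$.
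\end{proposition}

\begin{proof}
Write $\nu = \nu_{F, r}$. The curve $\phi_r(x) = \phi_r(y)$ contains the diagonal and the curves $\phi_i(x) = \zeta\phi_i(y)$ for $0 \le i < r$. These are $r + 1 \le \Delta$ distinct curves over $F$ of degree at most $\Delta$, and they are geometrically irreducible by Lemma~\ref{lem:irreducible}. The number of $F$-points on a geometrically irreducible projective plane curve of degree $\delta$, singular or not, differs from $Q + 1$ by at most $(\delta - 1)(\delta - 2)Q^{1/2}$ \cite{AP96}. So each of our curves has at least $Q - \Delta^2Q^{1/2}$ affine $F$-points. Any two of them have at most $\Delta^2$ points in common. Therefore
\[
\sum_{\theta \in F} \nu(\theta)^2 \ge (r + 1)Q - \Delta^3Q^{1/2} - \Delta^4 \ge \left(r + \frac{1}{2}\right)Q.
\]
We also have $\sum_\theta \nu(\theta) = Q$ and $\nu(\theta) \le \Delta$, which give
\[
\sum_{\theta \in F} \nu(\theta)^2 \le rQ + \Delta^2 \cdot \#\{\theta \in F \ : \ \nu(\theta) > r\}.
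\]
The first assertion follows. For the second, note that a root of $\phi_r(x) = \theta$ is obtained from $F$ by extracting $\ell$-th roots repeatedly. Since $\zeta \in F$, its degree over $F$ is a power of $\ell$.
\end{proof}

\section{Proof of Theorem~\ref{thm:polynomial}}
\label{sec:polynomial}
We begin with the main step. It opens with a power substitution, which raises degrees quickly while producing few conjugacy classes. Such substitutions were used by Hall \cite{Hal06} and Pollack \cite{Pol08} to construct irreducible polynomials.

\begin{proposition}
\label{prop:kill}
Let $\ell \neq p$ be a prime and let $S \subset \Fpbar \setminus \Fp$ be a finite set such that $\ell - 1 \mid \deg \theta$ for all $\theta \in S$. Then there is $f \in \sP$ with $f^*S = \emptyset$.
\end{proposition}

\begin{proof}
Choose an even power $Q_0$ of $p$ with $S \subset \FF_{Q_0}$ and put $M = Q_0 - 1$. Let $j$ be sufficiently large in terms of $M$ and $\ell$. Suppose that $x^{M^j} \in S$. The order $N$ of $x$ divides $M^{j + 1}$. It does not divide $M^j$, since $1 \notin S$. Hence $N \ge 2^j$. By Proposition~\ref{prop:roots}(i) we have $\deg x \ge 2^j/M$, and the elements of order $N$ fall into at most $M$ conjugacy classes over $\Fp$. Let $S_1$ contain one such $x$ from each conjugacy class that occurs. Then
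\[
\#S_1 \le M\tau(M^{j + 1}) \le r, \qquad \text{where } r = M(j + 2)^M.
\]
Put
\[
\Delta = \ell^r, \qquad Q_1 = p^{2^j/M}, \qquad \eta = Q_1^{-1/5}.
\]
As $\log \Delta$ grows polynomially in $j$ while $\log Q_1$ grows exponentially, we may assume that
\begin{equation}
\label{eq:size}
Q_1 \ge 16\Delta^6, \qquad 7r^2\eta < \frac{1}{2\Delta^2}.
\end{equation}

Take a finite field $E$ containing $S_1$ and let $\Gamma$ be the group of Section~\ref{sec:neutral}. Call $\theta \in E$ \emph{good} if the field $F_\theta = \Fp(\theta)$ contains $\mu_\ell$ and has at least $Q_1$ elements, and if $\theta \in \sO_{F_\theta}$. The elements of $S_1$ have degree divisible by $\ell - 1$, so they are good by Proposition~\ref{prop:roots}(ii). By Proposition~\ref{prop:orbit} we have
\begin{equation}
\label{eq:complement}
\#(F_\theta \setminus \sO_{F_\theta}) \le \eta \cdot \#F_\theta \quad \text{for all good } \theta.
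\end{equation}

Let $\Sigma$ be a set of $s$ good elements with $1 \le s \le r$. We claim that there is a neutral $g$ such that $(g \circ \phi_r)^*\Sigma$ consists of fewer than $s$ elements, all of them good. Let $\gamma \in \Gamma$ and let $g$ be a neutral polynomial which induces $\gamma^{-1}$. By \eqref{eq:composition}, \eqref{eq:neutral} and Proposition~\ref{prop:fibres} the set $(g \circ \phi_r)^*\Sigma$ is the disjoint union
\[
\Sigma_\gamma = \bigsqcup_{\theta \in \Sigma} \{x \in F_\theta \ : \ \phi_r(x) = \gamma\theta\}.
\]

Choose $\gamma$ uniformly at random and put $Y = \#\Sigma_\gamma$. For each $\theta \in \Sigma$ the point $\gamma\theta$ is uniformly distributed on $\sO_{F_\theta}$. The function $\nu_{F_\theta, r}$ has mean $1$ on $F_\theta$, so \eqref{eq:complement} gives
\begin{equation}
\label{eq:mean}
\mathbb{E}(Y) \le \frac{s}{1 - \eta} \le s + 2r\eta.
\end{equation}
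Let $\sB$ be the event that $\Sigma_\gamma$ has an element which is not good. It can occur only if $\gamma\theta \in \phi_r(F_\theta \setminus \sO_{F_\theta})$ for some $\theta \in \Sigma$. Thus
\begin{equation}
\label{eq:bad}
\Prob(\sB) \le \frac{s\eta}{1 - \eta} \le 2r\eta.
\end{equation}
Lastly, Proposition~\ref{prop:fibres} and \eqref{eq:complement}, applied to a single $\theta \in \Sigma$, show that
\begin{equation}
\label{eq:large}
\Prob(Y > r) \ge \frac{1}{2\Delta^2} - \eta.
\end{equation}

If the claim were false, we would have $Y \ge s$ outside $\sB$. Since $s \le r$, this would imply
\[
Y \ge s + \mathbf{1}_{Y > r} - (r + 1)\mathbf{1}_{\sB}
\]
for every $\gamma$. Taking expectations and using \eqref{eq:mean}, \eqref{eq:bad} and \eqref{eq:large} we would get
\[
\frac{1}{2\Delta^2} \le \bigl(2r + 1 + 2r(r + 1)\bigr)\eta \le 7r^2\eta.
\]
This contradicts \eqref{eq:size} and proves the claim.

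We apply the claim at most $r$ times, starting from $S_1$. In view of \eqref{eq:composition} we obtain $f_1 \in \sP$ with $f_1^*S_1 = \emptyset$. As $f_1$ is defined over $\Fp$, the same holds with $S_1$ replaced by the set of all conjugates of its elements. This set contains every $x$ with $x^{M^j} \in S$. Hence the power $f = f_1^{M^j}$ has the required property. It lies in $\sP$ because $p \nmid M$.
\end{proof}

We can now prove Theorem~\ref{thm:polynomial}. Let $A(n)$ be its assertion for all $S$, without the condition $f(0) = 0$. It is trivial for $n = 1$. If $m > 1$ and $f_1$ satisfies $A(m)$ for $S$, then $f_1^{-1}(S)$ is a finite set disjoint from $\Fp$. If $f_2$ satisfies $A(n)$ for this set, then $f_1 \circ f_2$ satisfies $A(mn)$ for $S$. Thus $A(m)$ and $A(n)$ imply $A(mn)$.

To prove $A(p)$ choose $Q$ with $S \subset \FF_Q$ and take $f = u^Q - u$. If $f(x) = \theta \in S$, then $x^{Q^i} = x + i\theta$ for all $i$. So $[\FF_Q(x) : \FF_Q] = p$, and this divides $\deg x/\deg \theta$.

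Let $\ell \neq p$ be a prime and assume that $A$ holds for all smaller primes. Then $A(p(\ell - 1))$ holds. Let $f_1$ be the polynomial which it provides for $S$. Proposition~\ref{prop:kill} applies to $f_1^{-1}(S)$ and gives a polynomial $f_2$. By \eqref{eq:composition} we have $(f_1 \circ f_2)^*S = \emptyset$, which is $A(\ell)$. By induction $A(n)$ holds for all $n$.

Finally, we may assume that $n > 1$ and enlarge $S$ so that it contains $\Fp^*$. Then $f(0)$ is an element of $\Fp$ which cannot lie in $S$, and so $f(0) = 0$.
\qed

\section{Proof of Theorem~\ref{thm:tower}}
\label{sec:tower}
Put $u_0 = t$ and $K_i = k(u_i)$. Let $i \ge 1$ and assume that $u_{i - 1}$ has been defined, with $t$ a non-constant polynomial in $u_{i - 1}$. Let $S_i \subset \Fpbar^*$ be the finite set of non-zero values of $u_{i - 1}$ at which the value of $t$ has degree at most $i$ over $k$. Let $f_i$ be given by Theorem~\ref{thm:polynomial} for $S_i$ and $n = i! \, [k : \Fp]$. We define $u_i$ by
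\[
u_{i - 1} = f_i(h_i(u_i)), \qquad h_i(u) = u^{N_i}(1 + u + u^{N_i}), \qquad N_i = p \cdot i!.
\]
Since $h_i' = u^{N_i}$, the extension $K_i/K_{i - 1}$ is separable. The places $u_i = 0$ and $u_i = \infty$ lie above $u_{i - 1} = 0$ and $u_{i - 1} = \infty$, with ramification indices divisible by $i!$.

\begin{lemma}
\label{lem:local degrees}
Let $v$ be a place of $K_0$ and let $n \ge 1$. If $i$ is sufficiently large, then $n$ divides the local degree $[K_{i, w} : K_{0, v}]$ for every place $w$ of $K_i$ above $v$.
\end{lemma}

\begin{proof}
Let $i \ge \max\{2, \deg v\}$. If $u_{i - 1}$ has a zero or a pole at $w$, then the ramification index of $w$ over $K_{i - 2}$ is divisible by $(i - 1)!$. Otherwise the value of $u_{i - 1}$ at $w$ lies in $S_i$. The value of $h_i(u_i)$ then has degree divisible by $i! \, [k : \Fp]$, so that $i! \mid \deg w$. In both cases $(i - 1)!$ divides $[K_{i, w} : K_{0, v}]\deg v$. It suffices to take $i > n\deg v$.
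\end{proof}

The rest is the usual argument for cyclotomic extensions, cf.\ \cite[II.3.3]{Ser02}. Let $K_\infty = \bigcup_i K_i$, let $L/K_\infty$ be a finite extension and let $\alpha \in \Br L$. Then $\alpha$ comes from a class $\alpha' \in \Br L'$ for some subfield $L' \subset L$ which is finite over $K_0$. Let $n$ be the order of $\alpha'$. Only finitely many places $v'$ of the global field $L'$ carry a non-zero invariant of $\alpha'$.

We apply Lemma~\ref{lem:local degrees} to the places of $K_0$ below them and to the integer $n \cdot [L' : K_0]!$. It shows that for large $i$ all local degrees of $L'K_i/L'$ above these $v'$ are divisible by $n$. Restriction multiplies each invariant by the local degree. So $\alpha'$ is everywhere locally trivial over $L'K_i$, and it is trivial there by the Albert--Brauer--Hasse--Noether theorem. As $L'K_i \subset L$, we conclude that $\alpha = 0$.
\qed

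\section{Proof of Theorems~\ref{thm:unirational} and \ref{thm:complexity}}
\label{sec:unirational}
Let $\Omega$ be the perfect closure of $K_\infty$. It is the directed union of the rational function fields
\begin{equation}
\label{eq:Omega}
k(u_i^{1/p^m}), \qquad i, m \ge 0.
\end{equation}
An algebraic extension of a field of dimension at most one has again dimension at most one. This applies to $\Omega$ and to all of its algebraic extensions. We shall use the following two classical results.
\begin{enumerate}[label=(\alph*)]
\item Over a perfect field of dimension at most one, every homogeneous space of a connected linear group has a rational point. This is due to Steinberg for torsors and to Springer in general \cite[III.2.3, III.2.4]{Ser02}.
\item Over a perfect field, every connected linear group is unirational \cite[Thm.~18.2]{Bor91}.
\end{enumerate}

Let $X$ be as in Theorem~\ref{thm:unirational}. The field $\Omega$ contains the perfect closure of $k(t)$. Hence the reduced generic fibre $V$ over $\Omega$ is almost homogeneous under a connected linear group $G$, and in particular it is integral. The dense geometric orbit is open and unique. It is therefore Galois invariant and descends to a homogeneous space $U \subset V$. By (a) there is a point in $U(\Omega)$. Its orbit map $G \to V$ is dominant, so $V$ is unirational over $\Omega$ by (b). The natural morphism $V \to X$ is dominant too. We thus have embeddings of fields over $k$
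\[
k(X) \subset \Omega(V) \subset \Omega(z_1, \dots, z_N),
\]
with independent variables $z_1, \dots, z_N$. As $k(X)$ is finitely generated over $k$, it lies in $k(u, z_1, \dots, z_N)$ for one of the fields $k(u)$ in \eqref{eq:Omega}. This proves Theorem~\ref{thm:unirational}.

Now let $X$ be as in Theorem~\ref{thm:complexity}. If there is a dense geometric orbit, we apply Theorem~\ref{thm:unirational} to $X \times \PP^1$. Otherwise Rosenlicht's theorem \cite{Ros56}, \cite{Ros63} gives a dense invariant open subset $X^\circ \subset X$ and a dominant morphism from $X^\circ$ to a curve $B$ over $k$ whose geometric fibres are orbits. Since $X$ is geometrically unirational, the smooth projective model of $B$ has genus zero by L\"uroth's theorem. It is isomorphic to $\PP^1_k$ because $k$ is finite. Theorem~\ref{thm:unirational} now applies to $X^\circ$, after shrinking $B$ if necessary.
\qed

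\begin{remark}
\label{rem:geometric}
Let $V$ be a reduced projective variety over a perfect field $L$, and assume that $V_{\bar{L}}$ is almost homogeneous. The automorphism group scheme of $V$ is locally of finite type. Its reduced identity component has a largest connected linear subgroup $G$ by Chevalley's theorem, and the formation of $G$ commutes with passing to $\bar{L}$. Any action of a connected linear group on $V_{\bar{L}}$ factors through $G_{\bar{L}}$. Thus $V$ is almost homogeneous over $L$.
\end{remark}

\begin{remark}
We do not claim that the parametrisation in Theorem~\ref{thm:unirational} is separable in general. It can be taken separable when the generic fibre is a Severi--Brauer variety, since Theorem~\ref{thm:tower} splits such a variety over some $K_i$.
\end{remark}

\section{Proof of Theorem~\ref{thm:two points}}
\label{sec:two points}
The places $u_i = 0$ are compatible as $i$ varies, and so are the places $u_i = \infty$. They define two inequivalent valuations $v_0$, $v_\infty$ of rank one on $\Omega$, both with residue field $k$. Let $F_0$, $F_\infty$ be the corresponding henselisations. They are algebraic over $\Omega$, so (a) of Section~\ref{sec:unirational} holds over them. Moreover, $\Omega$ is dense in $F_0 \times F_\infty$.

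We shall use the implicit function theorem over a henselian field $F$, see \cite[\S3.1]{GGMB14}. It says that a smooth morphism induces an open map on $F$-points. It also implies that $U(F)$ is dense in $Y(F)$ whenever $U$ is a dense open subset of a smooth variety $Y$. We say that a smooth geometrically integral variety $Y$ over $\Omega$ \emph{satisfies approximation} if $Y(\Omega)$ is dense in $Y(F_0) \times Y(F_\infty)$. By the above this property is a birational invariant, and it holds for affine spaces. The argument which follows is that of Colliot-Th\'el\`ene and Gille \cite{CTG04} for function fields of curves over algebraically closed fields.

\begin{lemma}
\label{lem:approximation}
Let $V$ be a homogeneous space of a connected linear group $G$ over $\Omega$ with connected geometric stabilisers. Then $V$ satisfies approximation.
\end{lemma}

\begin{proof}
Let $F$ be $F_0$ or $F_\infty$. By (a) there is a point $y \in V(\Omega)$. Its reduced stabiliser $H$ is a connected linear group. The reduced fibre of the orbit map $G \to V$ over an $F$-point is a torsor under $H_F$, and so it has an $F$-point by (a). Thus $G(F) \to V(F)$ is surjective and it suffices to treat $G$.

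By (a) the variety of Borel subgroups of $G$ has an $\Omega$-point. Let $T$ be a maximal torus of the corresponding Borel subgroup. Connected unipotent groups over a perfect field are split. Using the big cell of the reductive quotient of $G$, we see that $G$ is birational to the product of $T$ and an affine space. So it suffices to treat $T$.

Let $L/\Omega$ be a finite Galois extension which splits $T$. The Weil restriction $P = R_{L/\Omega}(T_L)$ is an open subset of an affine space and hence satisfies approximation. The norm $P \to T$ is surjective and its kernel is a torus. By (a) it is surjective on $F$-points, which proves the lemma.
\end{proof}

We now show by induction on $i$ that the smooth locus of $X_{i, \Omega}$ satisfies approximation. This is clear for $i = 0$. For $i \ge 1$ we spread out the homogeneous space, the group and its action. We obtain a smooth dense open subset $B \subset X_{i - 1}$ and a smooth morphism $Y \to B$ with $Y$ birational to $X_i$. After shrinking $B$, all of its fibres are homogeneous spaces of connected linear groups with connected geometric stabilisers, because these conditions are constructible.

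Let $U_0 \subset Y(F_0)$ and $U_\infty \subset Y(F_\infty)$ be non-empty open sets. Their images in $B(F_0)$ and $B(F_\infty)$ are open. By the induction hypothesis some $b \in B(\Omega)$ lies in both. Lemma~\ref{lem:approximation} applied to the fibre $Y_b$ gives an $\Omega$-point in $U_0 \times U_\infty$. This completes the induction and shows that $X_\Omega$ satisfies approximation.

Since $X$ is projective, there are reduction maps $X(F_0) \to X(k)$ and $X(F_\infty) \to X(k)$ with open fibres. The fibres over $x_0$ and $x_\infty$ are non-empty, as they contain these points themselves. So there is $z \in X(\Omega)$ which reduces to $x_0$ at $v_0$ and to $x_\infty$ at $v_\infty$. It is defined over a field $k(u)$ as in \eqref{eq:Omega}, on which $v_0$ and $v_\infty$ induce the places $u = 0$ and $u = \infty$. Thus $z$ extends to a morphism $\PP^1_k \to X$ with the required values. This proves Theorem~\ref{thm:two points}.
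\qed

\subsection*{Further attribution}
The averaging in Proposition~\ref{prop:kill} has two precedents. The number of rational preimages under iteration is treated as a martingale in R.~Jones, \emph{Iterated Galois towers, their associated martingales, and the $p$-adic Mandelbrot set}, Compos. Math. \textbf{143} (2007). The conservation of the average weight of a preimage in a finite automaton is used in J.~Friedman, \emph{On the road coloring problem}, Proc. Amer. Math. Soc. \textbf{110} (1990).

\end{document}
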